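\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{maincor}[mainthm]{Corollary}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\NN}{\mathbb N}
\newcommand{\F}{\mathcal F}
\newcommand{\RS}{\mathcal N}

\title[Canonical $S$-adic expansions]{Canonical $S$-adic expansions of linearly recurrent and finite rank subshifts}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Durand proved that a subshift is linearly recurrent if and only if it has a primitive and proper $S$-adic expansion with $S$ finite. We strengthen this existence theorem to a classification. Every infinite linearly recurrent subshift has an explicit finite set of such expansions that behave like continued fractions: their tails determine the subshift up to flow equivalence and are determined by its flow equivalence class, tails and heights do the same for conjugacy, and they are eventually periodic exactly for substitutive subshifts. The classification extends to all minimal subshifts of finite topological rank. It follows that conjugacy of these subshifts is hyperfinite, which answers a question of Gao, Li, Peng and Sun; that their mapping class groups are finite or virtually $\ZZ$; and that flow equivalence of primitive substitution subshifts is decidable.
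\end{abstract}

\maketitle

\section{Introduction}

All subshifts are two-sided, over finite alphabets, minimal and infinite. The shift is denoted by $T$. A subshift is \emph{linearly recurrent} (LR) if, for some $K$, consecutive occurrences of each nonempty word $u$ are at most $K|u|$ apart. It is \emph{substitutive} if it is conjugate to the subshift $X_\zeta$ of a primitive substitution $\zeta$. Two subshifts are \emph{flow equivalent} if there is an orientation preserving homeomorphism between their suspensions.

A morphism is \emph{positive} if the image of each letter contains every letter of the target alphabet. It is \emph{proper} if the images of the letters have a common first letter and a common last letter. For a \emph{directive sequence} $\sigma=(\sigma_n\colon A_{n+1}\to A_n^+)_{n\ge0}$, write $\sigma_{[m,n)}=\sigma_m\cdots\sigma_{n-1}$. We call $\sigma$
\begin{itemize}
\item \emph{finitary} if it contains finitely many distinct morphisms;
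\item \emph{primitive} if for each $m$ some $\sigma_{[m,n)}$ is positive;
\item \emph{uniformly primitive} if for some $s$ all $\sigma_{[m,m+s)}$ are positive.
\end{itemize}
Sequences $\sigma$ and $\tau$ have a \emph{common tail} if there are $m,n$ with $\sigma_{m+k}=\tau_{n+k}$ for all $k\ge0$. They have a common tail \emph{with equal heights} if $m,n$ can be chosen so that also $|\sigma_{[0,m)}(a)|=|\tau_{[0,n)}(a)|$ for every letter $a$.

\subsection*{Previous results}

The main theorem of Durand \cite[Proposition 1.1]{Du03} says that a subshift is LR if and only if it is generated by a finitary, uniformly primitive sequence of proper morphisms. He also showed that properness cannot be dropped. Later work gave $S$-adic characterizations of larger classes: finite topological rank (Donoso, Durand, Maass and Petite \cite{DDMP}), and linear or non-superlinear complexity (Espinoza \cite{Es}).

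These are existence theorems. The expansions depend on choices, which in \cite{Du03} are a point of the subshift and a sequence of scales. The known ways of comparing two expansions ask for an interleaving of them by auxiliary maps, after telescoping. This is the form of the Bratteli diagram criterion of Giordano, Putnam and Skau \cite{GPS}, of the complete invariant of Barge and Diamond \cite{BD} for substitutions, and of its extension by Clark and Hunton \cite{CH} to all one-dimensional minimal flows. For Sturmian subshifts much more is true: flow equivalence amounts to equality of tails of continued fractions (Fokkink; see \cite{BW}). To my knowledge, no classification by equality of tails was known for LR subshifts.

\subsection*{New results}

A \emph{right ray} of $X$ is a sequence $x_{[0,\infty)}$ with $x\in X$. It is \emph{left special} if two different letters can precede it in $X$. Left rays, right special left rays, and special finite words are defined in the same way. Let $\F$ be the class of subshifts with finitely many left special right rays and finitely many right special left rays. It contains all LR subshifts and all subshifts of finite topological rank (Lemma~\ref{class}).

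A left special ray $z$ is \emph{terminal} if no $z_{[k,\infty)}$ with $k\geq1$ is left special. For $X\in\F$, the set $Z(X)$ of terminal rays is finite and nonempty. In Section~\ref{construction} we attach to each $z\in Z(X)$, with no further choice, a directive sequence $\Lambda(X,z)$. We call it a \emph{canonical expansion} of $X$.

\begin{mainthm}\label{A}
A subshift $X$ is LR if and only if $X\in\F$ and one, equivalently each, of its canonical expansions is finitary and uniformly primitive.

In that case an explicit regrouping of the canonical expansions gives a finite nonempty set $\Sigma(X)$ of finitary, recognizable sequences of positive proper morphisms, each generating $X$. For all LR subshifts $X,Y$ and every $\sigma\in\Sigma(X)$:
\begin{enumerate}
\item $X$ and $Y$ are flow equivalent if and only if $\sigma$ has a common tail with a member of $\Sigma(Y)$;
\item $X$ and $Y$ are conjugate if and only if $\sigma$ has a common tail with equal heights with a member of $\Sigma(Y)$;
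\item $X$ is substitutive if and only if $\sigma$ is eventually periodic.
\end{enumerate}
\end{mainthm}

Thus the expansions in Durand's theorem can be chosen to be complete invariants. Statements (1) and (3) are analogues of the theorems of Serret and Lagrange on continued fractions. The classification does not need linear recurrence.

\begin{mainthm}\label{B}
Let $X,Y\in\F$ and $z\in Z(X)$. Then $\Lambda(X,z)$ is primitive and recognizable, and generates $X$. Moreover:
\begin{enumerate}
\item $X$ and $Y$ are flow equivalent if and only if $\Lambda(X,z)$ has a common tail with $\Lambda(Y,z')$ for some $z'\in Z(Y)$;
\item $X$ and $Y$ are conjugate if and only if this holds with equal heights;
\item $X$ is substitutive if and only if $\Lambda(X,z)$ is eventually periodic.
\end{enumerate}
\end{mainthm}

We give three applications. A Borel equivalence relation is \emph{hyperfinite} if it is an increasing union of a sequence of Borel equivalence relations with finite classes.

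\begin{maincor}\label{C}
Conjugacy, flip conjugacy and flow equivalence are hyperfinite on $\F$, and in particular on minimal subshifts of finite topological rank.
\end{maincor}

Hyperfiniteness of conjugacy was known for Toeplitz subshifts with growing blocks \cite{Ka}, for generalized Oxtoby subshifts \cite{DP}, and for Toeplitz subshifts of topological rank two \cite{GLPS}. Gao, Li, Peng and Sun ask whether it holds for Toeplitz subshifts of finite topological rank \cite[Problem 8.3]{GLPS}. Corollary~\ref{C} shows that it does, even without the Toeplitz hypothesis.

The \emph{mapping class group} $\mathcal M(X)$ is the group of isotopy classes of self flow equivalences of $X$.

\begin{maincor}\label{D}
Let $X\in\F$. If $X$ is not substitutive, then $\mathcal M(X)$ is finite, of order dividing $\#Z(X)$. If $X$ is substitutive, then $\mathcal M(X)$ has an infinite cyclic subgroup of index at most $\#Z(X)$.
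\end{maincor}

Schmieding and Yang \cite{SY} proved that $\mathcal M(X)$ is virtually $\ZZ$ in the substitutive case. For non-superlinear complexity they proved that it is virtually abelian, provided the dimension group has no nonzero infinitesimals. Corollary~\ref{D} removes that proviso, enlarges the class and strengthens the conclusion.

\begin{maincor}\label{E}
It is decidable whether the subshifts of two given aperiodic primitive substitutions are flow equivalent.
\end{maincor}

The corresponding result for conjugacy is due to Durand and Leroy \cite{DL22}, and we use it in the proof.

Our construction combines two known ideas: derived sequences \cite{Du98}, and the use of asymptotic orbits as base points \cite{BD}. The new step is Proposition~\ref{rigid}. It selects a chain of cylinders which, apart from finitely many terms, is preserved \emph{exactly} by flow equivalences.

\section{Preliminaries}

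We assume that every letter of the alphabet occurs in the subshift. Write $[u]=\{x\in X: x_{[0,|u|)}=u\}$, and let $p_X(n)$ be the number of words of length $n$ in $X$. Since $X$ is minimal and infinite, no ray of $X$ is eventually periodic.

For a nonempty clopen set $C\subset X$, let $T_C$ be the first return map. The \emph{return word} of $x\in C$ is $x_{[0,\rho)}$, where $\rho\ge1$ is its first return time. If $C=[u]$, the points with return word $w$ form the cylinder $[wu]$.

A \emph{flow code} from $X$ to $Y$ is a conjugacy $\varphi\colon(C,T_C)\to(D,T_D)$, where $C\subset X$ and $D\subset Y$ are nonempty clopen sets. Its restriction to a nonempty clopen subset of $C$ is again a flow code. Every orbit meets $C$, so $\varphi$ induces a bijection $\varphi_*$ from the orbits of $X$ to those of $Y$.

The $m$-th \emph{level} $X^{(m)}_\sigma$ of a primitive directive sequence $\sigma$ consists of the sequences all of whose factors occur in words $\sigma_{[m,n)}(a)$. The sequence \emph{generates} $X_\sigma^{(0)}$. It is \emph{recognizable} if, for each $m$, every $x\in X_\sigma^{(m)}$ can be written uniquely as
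\[
x=T^k\sigma_m(y),\qquad y\in X_\sigma^{(m+1)},\quad 0\le k<|\sigma_m(y_0)|.
\]

We use the following published results.

\begin{itemize}
\item[(F1)] A finitary sequence of positive proper morphisms generates an LR subshift \cite[Proposition 1.1]{Du03}.
\item[(F2)] If $X$ is LR, there is an integer $K\ge2$ with the following properties \cite{DHS}, \cite[Proposition 5]{Du00}. We have $p_X(n)\le Kn$. Each word of length $n$ occurs in each word of length $(K+1)n$. Each nonempty word $u$ has at most $K(K+1)^2$ return words, and their lengths lie between $|u|/K$ and $K|u|$.
\item[(F3)] If $\zeta$ is a primitive aperiodic substitution, then $X_\zeta$ is LR \cite{DHS}, and the constant sequence $(\zeta,\zeta,\dots)$ is recognizable (Moss\'e \cite{Mo}; see also \cite{BSTY}). In particular $\zeta\colon X_\zeta\to\zeta(X_\zeta)$ is a flow code.
\item[(F4)] Every flow code induces a flow equivalence, and every flow equivalence is isotopic to one so induced (Parry and Sullivan; see \cite[Theorem 4.1]{BCE}).
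\item[(F5)] Let $W$ be a set of at most $r$ words, each of length at least $\ell\geq1$. There is a set of at most $122r^7$ words that contains $x_{[-\ell,0)}$ whenever $x,x'$ are shifts of bi-infinite concatenations of words of $W$ with $x_{(-\infty,0)}=x'_{(-\infty,0)}$ and $x_0\ne x'_0$ (Espinoza and Maass \cite[Theorem 1.2]{EM}).
\end{itemize}

\begin{lemma}\label{class}
If $\liminf p_X(n)/n<\infty$, or if $X$ has finite topological rank, then $X\in\F$. In particular LR subshifts belong to $\F$.
\end{lemma}

\begin{proof}
This is known, and we recall the argument. If $X$ has $k$ distinct left special rays, then it has at least $k$ left special words of each large length. Hence $p_X(n+1)-p_X(n)\ge k$ for large $n$, and $k\le\liminf p_X(n)/n$. Right special rays are treated symmetrically.

If $X$ has topological rank $r$, it has Kakutani--Rokhlin partitions with at most $r$ towers, of arbitrarily large minimal height, which refine the partition by the letter $x_0$. Reading the towers gives sets $W$ as in (F5), with $\ell$ arbitrarily large, over which all points of $X$ factorize. So $X$ has at most $122r^7$ right special left rays. Reversing all words gives the other bound.
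\end{proof}

The next lemma gives the easy halves of statements (1)--(3) in both theorems.

\begin{lemma}\label{easy}
Let $\sigma,\tau$ be primitive recognizable sequences generating $X,Y$. If they have a common tail, then $X$ and $Y$ are flow equivalent. If they have a common tail with equal heights, then $X$ and $Y$ are conjugate. If $\sigma$ is eventually periodic, then $X$ is substitutive.
\end{lemma}

\begin{proof}
Put $h(a)=|\sigma_{[0,m)}(a)|$. By recognizability, $(y,k)\mapsto T^k\sigma_{[0,m)}(y)$ is a conjugacy from the tower over $X_\sigma^{(m)}$ with height function $h(y_0)$ onto $X$. The level $X_\sigma^{(m)}$ depends only on $(\sigma_n)_{n\ge m}$. This proves the first two claims.

For the third we use a standard construction (compare \cite{DHS}). For a suitable $m$ we have $X_\sigma^{(m)}=X_\eta$ with $\eta$ a positive substitution. Put $\psi(a)=(a,0)\cdots(a,h(a)-1)$. The tower is conjugate to the subshift generated by $\psi(X_\eta)$. For large $n$, each $\psi\eta^n(a)$ can be cut into $h(a)$ consecutive pieces, each containing all the letters $(b,k)$. Call these pieces $\zeta(a,0),\dots,\zeta(a,h(a)-1)$. Then $\zeta$ is positive and $\zeta\psi=\psi\eta^n$. Hence $X_\zeta$ is the subshift generated by $\psi(X_\eta)$.
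\end{proof}

\section{The canonical expansions}\label{construction}

Fix $X\in\F$. There are left special words of every length, and their prefixes are left special. By K\"onig's lemma there is a left special ray. For $x\in X$, the rays $x_{[m,\infty)}$, $m\in\ZZ$, are pairwise distinct, so only finitely many of them are left special. If there is one, then the last one is a terminal ray $z$, and we say that the orbit of $x$ \emph{ends in} $z$. Thus $Z(X)$ is finite and nonempty, and an orbit ends in at most one terminal ray.

Given left rays $y,y'$, there is at most one word $v$ with $y'=yv$, since $y'$ is not eventually periodic. So there is a least integer $R=R(X)\ge1$ such that
\begin{equation}\label{R}
\text{if $y$ and $yv$ are right special left rays, then } |v|<R.
\end{equation}

\subsection*{Selecting cylinders}

Fix $z\in Z(X)$. Call the sets $P_n=[z_{[0,n)}]$, $n\ge1$, the \emph{prefix cylinders} of $z$. The \emph{width} of a prefix cylinder $U$ is the number of $n\ge1$ with $P_n=U$. We say that $U$ is \emph{selected} if its width is at least $R$.

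Let $\RS$ be the set of $n\ge0$ such that $z_{[0,n)}$ is right special. With $P_0=X$, we have $P_{n+1}\ne P_n$ exactly when $n\in\RS$, and $0\in\RS$. The set $\RS$ is infinite. Otherwise $\bigcap_nP_n$ would be open, some orbit would visit it twice, and $z$ would be periodic. So the distinct prefix cylinders are the $P_b$ with $b\in\RS\setminus\{0\}$, and the width of $P_b$ is the distance from $b$ to the preceding element of $\RS$.

\begin{lemma}\label{gap}
There are infinitely many selected cylinders. List them as $U_i=P_{b_i}$, where $b_1<b_2<\cdots$ belong to $\RS$. Then the width of $U_i$ tends to infinity, and $U_{i+1}=P_{b_i+R}$ for all large $i$.
\end{lemma}

\begin{proof}
Fix $d\ge R$. We claim that only finitely many $n$ satisfy $n\in\RS$ and $n+d\in\RS$. Otherwise, take a sequence of such $n$ along which $v=z_{[n,n+d)}$ is constant, the sets of letters that can follow $z_{[0,n)}$ and $z_{[0,n+d)}$ are constant, and the words $z_{[0,n)}$, aligned on the right, converge to a left ray $y$. Then $y$ and $yv$ are right special, contradicting \eqref{R}.

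Consequently, for every large $n\in\RS$, the interval $[n+R,n+2R)$ does not meet $\RS$. Let $b$ be the least element of $\RS$ with $b\ge n+R$. Then $b\ge n+2R$, and the preceding element is less than $n+R$. So $P_b=P_{n+R}$ is selected. The elements of $\RS$ strictly between $n$ and $b$ give cylinders of width less than $R$. This proves the first assertion and, with $n=b_i$, the last one. Finally, the claim shows that each width $d\ge R$ occurs only finitely often.
\end{proof}

\subsection*{The morphisms}

For $i\ge1$ put $u_i=z_{[0,b_i)}$. The ray $z$ is a concatenation of return words to $U_i=[u_i]$, and by minimality all return words appear in it. Number them in order of first appearance as $\Theta_i(a)$, $a\in A_i=\{1,\dots,d_i\}$. The sets $[\Theta_i(a)u_i]$ partition $U_i$. We call them its \emph{atoms}, and we call $a$ the \emph{label} of the atom. For $i=0$, let $U_0=X$, let $u_0$ be empty, let $A_0$ be the alphabet of $X$, and let $\Theta_0$ be the identity.

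For $x\in U_i$, let $\pi_i(x)\in A_i^\ZZ$ be the sequence of labels along the $T_{U_i}$-orbit of $x$. Since $x=\Theta_i(\pi_ix)$, the map $\pi_i$ is a conjugacy from $(U_i,T_{U_i})$ onto an infinite minimal subshift $X_i$. In particular $\#A_i\ge2$.

For $c\in A_{i+1}$, take $x$ in the atom $c$ of $U_{i+1}$. Let $\lambda_i(c)\in A_i^+$ list the labels of the successive visits of $x$ to $U_i$, starting at time $0$ and stopping just before its first return to $U_{i+1}$. This word does not depend on $x$, because $x$ begins with $\Theta_{i+1}(c)u_{i+1}$ and $u_i$ is a prefix of $u_{i+1}$. We define
\[
\Lambda(X,z)=(\lambda_i\colon A_{i+1}\to A_i^+)_{i\ge0}.
\]
By construction $\Theta_i=\lambda_{[0,i)}$, and
\begin{equation}\label{compat}
\pi_i(x)=\lambda_{[i,j)}(\pi_jx)\qquad(i<j,\ x\in U_j).
\end{equation}

For example, if $X$ is Sturmian, then $z$ is the characteristic word and $R=1$. Each $\lambda_i$ with $i\ge1$ is then either $1\mapsto1,\ 2\mapsto12$ or $1\mapsto12,\ 2\mapsto1$, and we recover the additive continued fraction algorithm.

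\begin{lemma}\label{basic}
The sequence $\Lambda(X,z)$ is primitive and recognizable, and its $i$-th level is $X_i$. If $1\le i<j$ and $\lambda_{[i,j)}$ is positive, then every word $\lambda_{[i,j)}(c)$ begins with the letter $1$.
\end{lemma}

\begin{proof}
If $U_j$ has a return word of length $\ell$, then $u_j$ has period $\ell$. As $z$ is not periodic, $\min_c|\Theta_j(c)|\to\infty$. An occurrence of $\Theta_i(a)u_i$ is a visit to the atom $a$ of $U_i$. Therefore
\begin{equation}\label{positive}
\lambda_{[i,j)}\text{ is positive if every $\Theta_i(a)u_i$ occurs in every $\Theta_j(c)$.}
\end{equation}
By minimality this holds for large $j$, which proves primitivity. The words $\lambda_{[i,j)}(c)$ occur in the minimal subshift $X_i$, and their lengths tend to infinity with $j$. So $X_i$ is the $i$-th level.

Each point of $U_i$ is uniquely of the form $T_{U_i}^kx$, with $x\in U_{i+1}$ and $k\ge0$ less than the $T_{U_i}$-return time of $x$ to $U_{i+1}$. By \eqref{compat}, this is recognizability.

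For the last claim, note that the atom $1$ of $U_i$ is a prefix cylinder of $z$. So it either contains $U_j$ or is contained in $U_j$. In the first case each $\lambda_{[i,j)}(c)$ begins with $1$. In the second case $1$ can occur in $\lambda_{[i,j)}(c)$ only in the first position, and by positivity it does occur.
\end{proof}

\section{Rigidity and the proof of Theorem \ref{B}}

Primes denote the objects attached to $(Y,z')$.

\begin{prop}\label{rigid}
Let $X,Y\in\F$, let $\varphi\colon C\to D$ be a flow code from $X$ to $Y$, and let $z\in Z(X)$. There are $z'\in Z(Y)$ and integers $p,q,e$ such that the flow code $\Phi=T^{-q}\varphi T^p\colon T^{-p}C\to T^{-q}D$ satisfies, for all large $i$,
\[
U_i\subset T^{-p}C,\qquad \Phi(U_i)=U'_{i+e},\qquad \pi'_{i+e}\circ\Phi=\pi_i\ \text{ on }U_i,\qquad \lambda'_{i+e}=\lambda_i .
\]
Moreover, $\varphi_*$ maps the orbits ending in $z$ onto the orbits ending in $z'$.
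\end{prop}

\begin{proof}
For $x\in C$, let $0=t_0(x)<t_1(x)<\cdots$ be the nonnegative visit times of $x$ to $C$. Define $t'_j(y)$ for $y\in D$ in the same way. Then $\varphi(T^{t_j(x)}x)=T^{t'_j(\varphi x)}\varphi x$.

By compactness there is $r\ge1$ such that $x_{[-r,r]}$ determines whether $x\in C$ and, if so, determines the return word of $\varphi x$ to $D$. Take $r$ so that the same holds for $\varphi^{-1}$. Applying this at successive visits gives the following local rule, and its analogue for $\varphi^{-1}$.

\begin{itemize}
\item[(L)] Let $x\in C$ and $j\ge0$, and let $\tilde x\in X$ agree with $x$ on $[-r,t_j(x)+r]$. Then $\tilde x\in C$, $t_j(\tilde x)=t_j(x)$ and $t'_j(\varphi\tilde x)=t'_j(\varphi x)$, and $\varphi\tilde x$ agrees with $\varphi x$ on $[0,t'_j(\varphi x)]$.
\end{itemize}

\emph{Step 1: the ray $z'$.}
By minimality there are $x\in C$ and $p\ge r$ with $x_{[-p,\infty)}=z$. Put $y=\varphi x$. Since $z$ is left special, some $\tilde x\ne x$ agrees with $x$ on $[-p,\infty)$. By (L), $\varphi\tilde x$ agrees with $y$ on $[0,\infty)$, and it is different from $y$. So some ray $y_{[m,\infty)}$ is left special, and there is $q\in\ZZ$ such that $z'=y_{[-q,\infty)}$ is terminal.

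Replacing $x,y$ by $T_C^kx,T_D^ky$ for a large $k$ increases both $p$ and $q$. We may thus assume $p,q\ge r$. From now on $t_j=t_j(x)$ and $t'_j=t'_j(y)$.

\smallskip
\emph{Step 2: the prefix cylinders interlace with bounded delay.}
Let $B_j$ be the set of points of $X$ that agree with $x$ on $[0,t_j]$. Let $B'_j$ be the set of points of $Y$ that agree with $y$ on $[0,t'_j]$.

As $z$ is terminal, none of the rays $x_{[m,\infty)}$ with $-p<m\le0$ is left special. So for large $j$ none of the words $x_{[m,t_j]}$ with $-p<m\le0$ is left special. Extending to the left one letter at a time, we see that every point of $B_j$ agrees with $x$ on $[-p,t_j]$. The same argument applies to $y$. Hence, for large $j$,
\begin{equation}\label{BP}
B_j=T^pP_{t_j+p+1},\qquad B'_j=T^qP'_{t'_j+q+1}.
\end{equation}
We have $p,q\ge r$, $t_{j+r}\ge t_j+r$ and $t'_j\ge t'_{j-r}+r$. So (L) and its analogue give, for large $j$, that $B_j\subset C$, $B'_j\subset D$ and
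\begin{equation}\label{sandwich}
\varphi(B_{j+r})\subset B'_j\subset\varphi(B_{j-r}).
\end{equation}

\emph{Step 3: selected cylinders correspond.}
The gaps $t_{j+1}-t_j$ are bounded, and the width of $U_i$ tends to infinity by Lemma~\ref{gap}. By \eqref{BP}, we thus have $B_j=T^pU_i$ for all $j$ in an interval $J_i$ whose length and left endpoint tend to infinity with $i$.

Whenever $j-r$ and $j+r$ lie in $J_i$, the two outer sets in \eqref{sandwich} coincide. Then $B'_j=\varphi(T^pU_i)$, that is,
\[
\Phi(U_i)=P'_{t'_j+q+1}.
\]
For large $i$ this holds for at least $R(Y)$ values of $j$. So $\Phi(U_i)$ is a selected prefix cylinder of $z'$.

The situation is now symmetric in $(X,x)$ and $(Y,y)$. Hence $\Phi^{-1}$ also maps all but finitely many selected cylinders to selected cylinders. Thus $\Phi$ gives an inclusion preserving bijection between cofinite subsets of the chains $(U_i)$ and $(U'_i)$. Such a bijection is eventually a translation, so $\Phi(U_i)=U'_{i+e}$ for some $e$ and all large $i$. Being a flow code, $\Phi$ conjugates the first return maps of these two sets.

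\smallskip
\emph{Step 4: atoms correspond.}
Take $i$ large, so that in particular $b_i>p+r$ and $b'_{i+e}>q+r$. Let $v,\tilde v\in U_i$ have the same return word $w$. The points $\xi=T^pv$ and $\tilde\xi=T^p\tilde v$ agree on $[-p,|w|+b_i-p)$, which contains $[-r,|w|+r]$. Also $|w|=t_j(\xi)$ for some $j$, since $T^{|w|}\xi\in T^pU_i\subset C$.

Put $\ell=t'_j(\varphi\xi)$. By (L), $\varphi\xi$ and $\varphi\tilde\xi$ agree on $[0,\ell]$, and
\[
\varphi(T^{|w|}\xi)=T^\ell\varphi\xi,\qquad \varphi(T^{|w|}\tilde\xi)=T^\ell\varphi\tilde\xi .
\]
So $\ell$ is the first return time of both $\varphi\xi$ and $\varphi\tilde\xi$ to $T^qU'_{i+e}$. Since these points lie in $T^qU'_{i+e}$, they also agree on $[-q,0)$. Therefore $\Phi v$ and $\Phi\tilde v$ have the same return word to $U'_{i+e}$. The same argument applies to $\Phi^{-1}$, so $\Phi$ maps atoms onto atoms.

\smallskip
\emph{Step 5: labels and morphisms correspond.}
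The atoms of $U_i$ are labelled in the order of first visit by the forward orbit of $T^{-p}x$. Those of $U'_{i+e}$ are labelled in the order of first visit by the forward orbit of $T^{-q}y=\Phi(T^{-p}x)$. So $\Phi$ preserves labels, and $\pi'_{i+e}\Phi=\pi_i$. The morphism $\lambda_i$ was defined in terms of $T_{U_i}$ and the labelled atoms of $U_i$ and $U_{i+1}$. Hence $\lambda'_{i+e}=\lambda_i$.

Finally, $\Phi$ maps $\bigcap_iU_i$, the set of points with right ray $z$, onto the set of points with right ray $z'$. Since $\Phi_*=\varphi_*$, the last assertion follows.
\end{proof}

By the last assertion of the proposition, $z'$ depends only on $z$ and $\varphi_*$. The map $z\mapsto z'$ is a bijection $Z(X)\to Z(Y)$, and it is compatible with composition of the maps $\varphi_*$.

\begin{proof}[Proof of Theorem \ref{B}]
The first assertion is Lemma~\ref{basic}, and the three ``if'' parts follow from Lemma~\ref{easy}. The ``only if'' part of (1) follows from (F4) and Proposition~\ref{rigid}.

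If $\varphi\colon X\to Y$ is a conjugacy, then $\Phi$ commutes with $T$ and so preserves return times. Thus $|\Theta_i(a)|=|\Theta'_{i+e}(a)|$ for all $a$ and all large $i$. This proves (2).

For (3), by (2) and (F3) we may assume $X=X_\zeta$. Each $\zeta^n$ is a flow code by (F3), and $(\zeta^n)_*=(\zeta_*)^n$. Replacing $\zeta$ by a power, we may assume that $|\zeta(a)|\ge2$ for all $a$ and that $\zeta_*$ fixes $z$. Proposition~\ref{rigid} then gives $e$ with $\lambda_{i+e}=\lambda_i$ for large $i$. The map $\Phi=T^{-q}\zeta T^p$ at least doubles distances along orbits, so $|\Theta_{i+e}(a)|\ge2|\Theta_i(a)|$. Hence $e\ne0$, and $\Lambda(X,z)$ is eventually periodic.
\end{proof}

\section{Linear recurrence and the proof of Theorem \ref{A}}

\begin{lemma}\label{LR}
If $X$ is LR, then every $\Lambda(X,z)$ is finitary and uniformly primitive.
\end{lemma}

\begin{proof}
Let $K$ be as in (F2). Then $\#A_i\le K(K+1)^2$ for $i\ge1$. For large $i$ we have $U_{i+1}=P_{b_i+R}$ and $b_i\ge R$. So the return words to $U_{i+1}$ have length at most $2Kb_i$, while those to $U_i$ have length at least $b_i/K$. Hence $|\lambda_i(c)|\le2K^2$, and the sequence is finitary.

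We claim that $\RS\cap[n,2n)$ has at most $2K^2$ elements for each $n\ge1$. All words of length $2n$ occur in one fixed word of length $2(K+1)n$, at starting positions in $[0,2Kn]$. Occurrences of $z_{[0,n)}$ are at least $n/K$ apart. So at most $2K^2+1$ words of length $2n$ begin with $z_{[0,n)}$. One of them is $z_{[0,2n)}$. For each $m\in\RS\cap[n,2n)$ there is another, which first differs from $z$ at position $m$. This proves the claim.

It follows that $b_{i+2K^2}\ge2b_i$ for all $i\ge1$. Put $s=2K^2\lceil\log_2(K(K+1)^2)\rceil$. Then
\[
|\Theta_{i+s}(c)|\ge b_{i+s}/K\ge(K+1)^2b_i,\qquad |\Theta_i(a)u_i|\le(K+1)b_i .
\]
By (F2) and \eqref{positive}, $\lambda_{[i,i+s)}$ is positive for all $i\ge1$. Every letter of $A_0$ occurs in some $\lambda_0(a)$, so $\lambda_{[i,i+s+1)}$ is positive for all $i\ge0$.
\end{proof}

\subsection*{Regrouping}

Suppose $X\in\F$ and $\Lambda(X,z)$ is finitary and uniformly primitive. Let $s\ge1$ be the least integer such that $\lambda_{[i,i+s)}$ is positive for all large $i$. Note that $s$ depends only on the tail of $\Lambda(X,z)$. Let $i_0\ge1$ be the least index from which this positivity holds. For $i_0+2s\le k<i_0+4s$, put
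\[
\beta_0=\lambda_{[0,k)},\qquad \beta_n=\lambda_{[k+2s(n-1),\,k+2sn)}\quad(n\ge1).
\]
These morphisms are positive. For $i\ge i_0$, Lemma~\ref{basic} shows that all images of $\lambda_{[i,i+2s)}$ begin with $\lambda_{[i,i+s)}(1)$, a word of length at least $2$. So for each $n\ge0$ the words $\beta_n(a)$ have a common prefix $c_nc'_n$ of length $2$.

We now use the rotation trick for left proper morphisms (compare \cite{DL12}). Define $\sigma_n$ by
\[
c_n\,\sigma_n(a)=\beta_n(a)\,c_n .
\]
Each $\sigma_n(a)$ begins with $c'_n$ and ends with $c_n$, and $\sigma_n$ has the same incidence matrix as $\beta_n$. Thus $\sigma^{z,k}=(\sigma_n)_{n\ge0}$ is a finitary sequence of positive proper morphisms, with the same heights as $\beta$.

On two-sided sequences we have $\sigma_n(y)=T\beta_n(y)$. So $\sigma_n$ maps $X_\beta^{(n+1)}$ into $X_\beta^{(n)}$. The words $\sigma_{[m,n)}(a)$ therefore occur in the minimal subshift $X_\beta^{(m)}$, and their lengths tend to infinity with $n$. Hence $\sigma^{z,k}$ has the same levels as $\beta$, and it generates $X$. It is recognizable, because $\beta$ is and because $x=T^j\sigma_n(y)$ is equivalent to $T^{-1}x=T^j\beta_n(y)$.

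For an LR subshift $X$, we define $\Sigma(X)$ to be the finite set of all the sequences $\sigma^{z,k}$, with $z\in Z(X)$ and $k$ as above.

\begin{proof}[Proof of Theorem \ref{A}]
If $X$ is LR, Lemmas~\ref{class} and~\ref{LR} show that $X\in\F$ and that all its canonical expansions are finitary and uniformly primitive. Conversely, if one of them has these properties, then (F1) applied to $\sigma^{z,k}$ shows that $X$ is LR.

The ``if'' parts of (1)--(3) follow from Lemma~\ref{easy}. For the converses, let $\sigma=\sigma^{z,k}$. If $Y$ is flow equivalent to $X$, there are $z'$ and $e$ with $\lambda'_{i+e}=\lambda_i$ for large $i$. The integer $s$ is then the same for $(X,z)$ and $(Y,z')$. Choose the admissible index $k'$ for $(Y,z')$ with $k'\equiv k+e\pmod{2s}$. Then $\sigma^{z,k}$ and $\sigma^{z',k'}$ have a common tail.

If $Y$ is conjugate to $X$, we can also arrange that $|\Theta_i(a)|=|\Theta'_{i+e}(a)|$ for large $i$. The common tail then has equal heights. If $X$ is substitutive, then $\Lambda(X,z)$ is eventually periodic, and hence so is $\sigma^{z,k}$.
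\end{proof}

\section{Hyperfiniteness}

We use two facts from descriptive set theory. First, the tail equivalence relation of a countable-to-one Borel map is hyperfinite \cite[Section 8]{DJK}. Second, let $E\subset F$ be countable Borel equivalence relations such that each $F$-class contains finitely many $E$-classes. If $E$ is hyperfinite, then so is $F$ \cite[Proposition 1.3(vii)]{JKL}.

\begin{proof}[Proof of Corollary \ref{C}]
We take alphabets to be finite subsets of $\NN$, and give the set of subshifts its usual standard Borel structure, coming from the Hausdorff metric.

Over a fixed alphabet, consider the compact space of all closed shift invariant sets. The set of pairs $(X,z)$ with $z$ a left special ray of $X$ is closed. So the set of $X$ with at least $k$ such rays is the projection of a $\sigma$-compact set, and is Borel. The same holds for right special rays. Hence $\F$ is Borel. For each $d$, the existence of right special left rays $y$ and $yv$ with $|v|=d$ is a closed condition on $X$. So $R(X)$ is a Borel function on $\F$.

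The set $\{(X,z):X\in\F,\ z\in Z(X)\}$ is Borel, with finite nonempty sections. By the Lusin--Novikov theorem it is a countable union of graphs of Borel functions on $\F$. Let $X\mapsto z_X$ be one of them. Given $R(X)$, each $\lambda_i$ is determined by a finite prefix of $z$ and a finite part of the language of $X$. Hence $(X,z)\mapsto\Lambda(X,z)$ is a Borel map into $\mathcal S^\NN$, where $\mathcal S$ is the countable set of all morphisms. By Theorem~\ref{B}, flow equivalence and conjugacy are Borel relations on $\F$.

Write $X\mathrel EY$ if $\Lambda(X,z_X)$ and $\Lambda(Y,z_Y)$ have a common tail. The map $X\mapsto\Lambda(X,z_X)$ is injective, since its value generates $X$. The shift on $\mathcal S^\NN$ is countable-to-one. So $E$ is hyperfinite by the first fact.

By Theorem~\ref{B}(1), $E$ is contained in flow equivalence. Moreover, if $Y$ is flow equivalent to $X$, then $\Lambda(Y,z_Y)$ has a common tail with one of the sequences $\Lambda(X,z)$, $z\in Z(X)$. So the flow equivalence class of $X$ in $\F$ contains at most $\#Z(X)$ classes of $E$. By the second fact, flow equivalence is hyperfinite.

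Conjugacy is a Borel subrelation of flow equivalence, so it is hyperfinite too. Each flip conjugacy class contains at most two conjugacy classes, and the second fact applies again.
\end{proof}

\section{Mapping class groups}

\begin{proof}[Proof of Corollary \ref{D}]
A self flow equivalence of a minimal Cantor system is isotopic to the identity if and only if it preserves every orbit \cite[Proposition 3.1]{SY}. Together with (F4), this identifies $\mathcal M(X)$ with the group of permutations $\varphi_*$, where $\varphi$ runs over the flow codes from $X$ to itself. By Proposition~\ref{rigid} this group acts on $Z(X)$.

Fix $z\in Z(X)$ and let $G_z$ be its stabilizer. Consider the subgroup
\[
H_z=\{e\in\ZZ:\lambda_{i+e}=\lambda_i\text{ for all large }i\}
\]
of $\ZZ$. We show that $G_z\cong H_z$.

For $e\in H_z$ and large $i$ we have $X_{i+e}=X_i$. So $\pi_{i+e}^{-1}\pi_i\colon U_i\to U_{i+e}$ is a flow code. By \eqref{compat}, increasing $i$ only restricts this map. It therefore defines an element $g_e\in\mathcal M(X)$ independent of $i$. The map preserves $\bigcap_jU_j$, so $g_e\in G_z$. Clearly $g_{e+f}=g_eg_f$. By Proposition~\ref{rigid}, every element of $G_z$ is of the form $g_e$.

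Suppose that $g_e$ is the identity for some $e>0$. Fix a large $i$. Replacing $e$ by a multiple, we may assume that $\eta=\lambda_{[i,i+e)}$ is positive, so that $|\eta(a)|\ge2$ for all $a$. In the coordinates $\pi_i$, the flow code defining $g_e$ is $\pi_i\pi_{i+e}^{-1}=\eta$. So each $y\in X_i$ satisfies $\eta(y)=T^ky$ for some $k\in\ZZ$.

For fixed $k$ and $n>|k|$, this equation determines $y_{[-n-1,n+1)}$ from $y_{[-n,n)}$. So it has finitely many solutions. Then $X_i$ is countable, which is impossible for an infinite minimal subshift. Hence $e\mapsto g_e$ is an isomorphism $H_z\to G_z$.

Now apply Theorem~\ref{B}(3). If $X$ is not substitutive, every $H_z$ is trivial. Then $\mathcal M(X)$ acts freely on $Z(X)$, and its order divides $\#Z(X)$. If $X$ is substitutive, then $G_z\cong\ZZ$, and its index is at most $\#Z(X)$.
\end{proof}

\section{Decidability of flow equivalence}

By (F4) and Proposition~\ref{rigid}, we have the following criterion.

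\begin{itemize}
\item[$(*)$] Subshifts $X,Y\in\F$ are flow equivalent if and only if there are nonempty words $u,v$ such that the systems induced on the \emph{cylinders} $[u]\subset X$ and $[v]\subset Y$ are conjugate.
\end{itemize}

A primitive substitution subshift has finitely many induced systems on cylinders, up to conjugacy \cite{Du98,HZ}. We need an effective form of this fact, and include a proof. Recall that the set of words of a given length in $X_\zeta$ is computable from $\zeta$.

\begin{lemma}\label{list}
Given an aperiodic primitive substitution $\zeta$, one can compute $N$ such that the system induced by $X_\zeta$ on any cylinder is conjugate to the system induced on a union of cylinders of length $N$.
\end{lemma}

\begin{proof}
Passing to a power, assume $2\le|\zeta(a)|\le m$ for all $a$. By (F3), each $x\in X_\zeta$ is cut in a unique way into the images of the letters of a point of $X_\zeta$. By compactness there is $L$ such that $x_{[-L,L]}$ determines whether an image $\zeta(a)$ in this decomposition starts at $0$ and, if so, determines $a$. Whether a given $L$ has this property can be checked on the images of the words of length $2L+1$. So such an $L$ can be computed. Put $Q=L+m$.

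Let $C\subset X_\zeta$ be nonempty and let $s\le t$. Call $(C,[s,t])$ \emph{admissible} if all points of $C$ agree on $[s,t]$ and membership in $C$ depends only on the coordinates in $[s-Q,t+Q]$. Every pair $([u],[0,|u|-1])$ is admissible.

Suppose that $(C,[s,t])$ is admissible and $t-s\ge2Q$. All points of $C$ have the same cuts in $[s+L,t-L]$, with the same letters. Let $k$ and $k'$ be the first and last of these cuts. Then $k\le s+Q-1$ and $k'\ge t-Q+1$, so $k<k'$. Let $w$ be the word formed by the letters whose images fill $[k,k')$, and put
\[
C'=\{y\in X_\zeta:\zeta(y)\in T^kC\}.
\]
Since $T^kC\subset\zeta(X_\zeta)$ and $\zeta$ is a flow code, the systems induced on $C'$ and $C$ are conjugate.

All points of $C'$ begin with $w$. Suppose $y\in C'$ and $\tilde y\in X_\zeta$ agree on $[-Q,|w|-1+Q]$. Then $T^{-k}\zeta(y)$ and $T^{-k}\zeta(\tilde y)$ agree on $[k-2Q,k'+2Q-1]$, which contains $[s-Q,t+Q]$. So $\tilde y\in C'$. Thus $(C',[0,|w|-1])$ is admissible, and $|w|\le(t-s)/2$.

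Iterating, we reach an admissible pair with $t-s<2Q$. A shift of its set is a union of cylinders of length $N=4Q$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{E}]
For each of the two substitutions, compute $N$ as in Lemma~\ref{list}, and list the finitely many nonempty unions of cylinders of length $N$. By $(*)$ and (F4), the subshifts are flow equivalent if and only if the system induced on some set in the first list is conjugate to the system induced on some set in the second.

Conjugacy of subshifts generated by uniformly recurrent morphic sequences is decidable \cite[Corollary 1.2]{DL22}. Here a morphic sequence is the image of a fixed point of a prolongable morphism under a second, possibly erasing, morphism. So it suffices to present each of our induced systems in this form.

Let $C=\bigcup_{w\in W}[w]\subset X_\zeta$, with $W$ a nonempty set of words of length $N$. Compute $M$ such that every word of length $M-1$ contains a word of $W$. For $x\in C$, the block $x_{[0,M)}$ determines the return word of $x$. Hence
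\[
x\longmapsto\big((T_C^jx)_{[0,M)}\big)_{j\in\ZZ}
\]
is a conjugacy from $(C,T_C)$ onto a minimal subshift.

Let $\xi$ be a one-sided fixed point of a power of $\zeta$. The sequence $(\xi_{[n,n+M)})_{n\ge0}$ is a fixed point of the associated $M$-block substitution, which is computable \cite[Chapter 5]{Qu}. Erase from it the blocks that do not begin with a word of $W$. The result is an explicit morphic sequence. It is a right ray of the minimal subshift above, so it is uniformly recurrent and generates that subshift.
\end{proof}

\end{document}
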